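\documentclass{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{rem}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Gam}{\Gamma}
\newcommand{\Lam}{\Lambda}
\newcommand{\Del}{\Delta}
\newcommand{\al}{\alpha}
\newcommand{\h}{\mathfrak h}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}

\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\Var}{Var}

\title{Low-dimensional representations and commutator subgroups of congruence lattices in $\mathrm{PU}(n,1)$}
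\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that cocompact congruence lattices of simplest type in $\PU(n,1)$ are superrigid in low degree. If $n$ is large in terms of $m$ and the degree of the field of definition, then every $m$-dimensional complex representation has virtually nilpotent image, whatever the level. We prove the same for $m$-dimensional rational representations of all congruence lattices of simplest type, cocompact or not, with a bound on $n$ depending only on $m$. In all sufficiently large dimensions, every such lattice has finitely generated commutator subgroup, and the associated ball quotients do not dominate any variety of general type of small positive dimension.
\end{abstract}

\section{Introduction}\label{sec:Intro}

A ball quotient is a manifold $M=\B^n/\Gam$, where $\B^n$ is the unit ball in $\C^n$ and $\Gam$ is a torsion-free lattice in $\PU(n,1)$. The standard examples come from a totally real field $F$, a CM extension $E/F$, and a Hermitian space $V$ over $E$ that has signature $(n,1)$ at one real place of $F$ and is definite at the others. In this paper, a \emph{congruence lattice defined over $F$} is a lattice in $\PU(n,1)$ that contains the image of a congruence subgroup of $\SU(V)(F)$. These are the congruence lattices of simplest type. For $n\ge2$ they are cocompact exactly when $F\ne\Q$, and every nonuniform arithmetic lattice is commensurable with one of them.

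The superrigidity theorems of Margulis, Corlette, and Gromov--Schoen leave out only real and complex hyperbolic lattices. In the real case superrigidity fails badly in every dimension, since lattices of simplest type virtually surject onto nonabelian free groups \cite{Lub}. In the complex case, congruence lattices of deep enough level have infinite abelianization \cite{Kaz,Shi}, and some lattices in $\PU(2,1)$ and $\PU(3,1)$ surject onto Fuchsian groups \cite{Der}. A basic problem is to decide how much of this flexibility survives as $n$ grows. Klingler \cite{Kli} proved rigidity theorems for representations of dimension less than $n$ of certain lattices defined by division algebras. His method rests on the absence of symmetric differentials of low degree, so it cannot apply once $b_1(M)>0$. Our main result is that for congruence lattices of large dimension, only the nilpotent representations remain.

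\begin{thm}\label{thm:Main1}
For all $m$ and $d$ there is an integer $N(m,d)$ with the following property. If $n\ge N(m,d)$ and $\Gam\subset\PU(n,1)$ is a cocompact congruence lattice defined over a field of degree at most $d$, then every homomorphism $\Gam\to\GL_m(\C)$ has virtually nilpotent image.
\end{thm}

The bound is independent of the level and of the Hermitian form. One cannot replace ``virtually nilpotent'' by ``finite'', because $b_1(\Gam)$ can be positive. Much of the theorem holds with no restriction on the field, and for nonuniform lattices as well.

\begin{thm}\label{thm:Main2}
For every $m$ there is an integer $N(m)$ such that the following hold for every congruence lattice $\Gam\subset\PU(n,1)$ with $n\ge N(m)$, cocompact or not.
\begin{enumerate}
\item Every homomorphism $\Gam\to\GL_m(\Q)$ has virtually nilpotent image.
\item If $H$ is a simple adjoint complex algebraic group with $\dim H\le m$, then there are only finitely many conjugacy classes of Zariski dense homomorphisms $\rho:\Gam\to H$. For each of them, all eigenvalues of $\Ad\rho$ are algebraic integers.
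\item Every subgroup of index at most $m$ in $\Gam$ has finitely generated commutator subgroup.
\end{enumerate}
\end{thm}

Di Cerbo and Stover \cite{DS}, following \cite{Sto}, used fibrations over elliptic curves to construct a tower of nonuniform lattices in $\PU(2,1)$ with infinite abelianization and finitely generated commutator subgroup. Llosa Isenrich and Py \cite{LP} showed that deep enough cocompact lattices of simplest type have a dense set of characters whose kernels have strong finiteness properties. By part (3), in large dimension \emph{every} congruence tower consists of lattices with finitely generated commutator subgroup, and \emph{every} character has finitely generated kernel. Part (1), with Deligne's semisimplicity theorem, shows that a smooth projective family over a congruence ball quotient has finite monodromy on each cohomology group of rank at most $m$.

Both theorems rest on the following geometric statement.

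\begin{thm}\label{thm:Main3}
For every $k$ there is an integer $N'(k)$ such that, if $n\ge N'(k)$ and $\Gam\subset\PU(n,1)$ is a neat congruence lattice, then $\B^n/\Gam$ has no dominant rational map to a variety of general type of dimension between $1$ and $k$.
\end{thm}

There are two new ingredients. The first is analytic. The length of a pluricanonical form pulled back from a $k$-dimensional variety has Rayleigh quotient at most $k(k+1)$, independently of $n$. The first eigenvalue of a congruence ball quotient grows with $n$, so this length is nearly constant, and that cannot happen for all members of a pencil. The use of the first eigenvalue to obstruct maps goes back to Yang--Yau \cite{YY} and Abramovich \cite{Abr}, and for $k=1$ our inequality is a relative of the sum rules in \cite{KMP}. The second ingredient is arithmetic. Every $(1,1)$-class satisfies a linear relation with a bounded number of its Hecke translates. Applied to the curvature class of a variation of Hodge structure, this relation forces a functional dependence among the translated period maps.

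The relation is deduced from a theorem of Bergeron, Millson and Moeglin \cite{BMM}. Their proof uses the endoscopic classification for unitary groups, and Theorem \ref{thm:Main1} inherits its reliance on the stabilization of the twisted trace formula. Theorems \ref{thm:Main2} and \ref{thm:Main3} do not use that classification.

In \S\ref{sec:Prelim} we collect the facts we need about ball quotients, Shafarevich maps, and Higgs bundles. Theorems \ref{thm:Main3}, \ref{thm:Main2} and \ref{thm:Main1} are then proved, in that order, in \S\ref{sec:Gap}, \S\ref{sec:Rigid} and \S\ref{sec:Hecke}.

\section{Preliminaries}\label{sec:Prelim}

\subsection{Congruence ball quotients, their compactifications and their first eigenvalue}\label{ssec:Ball}

We give $\B^n$ the K\"ahler form $\kappa=-\frac i2\partial\bar\partial\log(1-|z|^2)$, which has holomorphic sectional curvature $-4$. Put $G=\SU(V)$ and assume $n\ge3$. Unless we say otherwise, $\Gam$ is a neat congruence subgroup of $G(F)$ and $M=\B^n/\Gam$. For a subgroup $\Gam_i$ of finite index we write $M_i=\B^n/\Gam_i$. We let $X_i$ be $M_i$ in the compact case, and its smooth projective toroidal compactification otherwise \cite{AMRT}.

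In the noncompact case, each cusp group is a lattice in the Heisenberg group of dimension $2n-1$, and $\pi_1(X_i)$ is the quotient of $\Gam_i$ by the normal closure of the centers of the cusp groups. If $(z,q)$ are local coordinates in which the boundary is $q=0$, and $t=-\log|q|$, then the metric is comparable to
\begin{equation}\label{eq:cusp}
\frac{|dz|^2}{t}+\frac{|dq|^2}{|q|^2t^2}.
\end{equation}

There is always a smooth projective subvariety $Y_i\subset M_i$ with $\pi_1(Y_i)=\Gam_i$. In the compact case take $Y_i=M_i$. Otherwise take a general hyperplane section of the Baily--Borel compactification, which misses the cusps, and apply the Goresky--MacPherson Lefschetz theorem; see \cite{Tol}.

Let $\lambda_1(M)$ be the bottom of the spectrum of the Laplacian on functions orthogonal to the constants. Then
\begin{equation}\label{eq:gap}
\lambda_1(M)\ge n-\tfrac14 .
\end{equation}
This is a standard consequence of the restriction principle of Burger and Sarnak \cite{BS}. Indeed, a spectral value $n^2-\sigma^2$ with $0<\sigma<n$ has a spherical function of size $e^{(\sigma-n)t}$ at distance $t$. Restrict to the special unitary group of a plane in $V$ of signature $(1,1)$. Selberg's bound $3/16$ holds for that group by \cite{GJ} and the Jacquet--Langlands correspondence, and it gives decay $O(e^{(-1/2+\epsilon)t})$. Thus $\sigma\le n-\frac12$. See \cite{BC} for the optimal bound $4(n-1)$.

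\subsection{Small representations and Shafarevich maps}\label{ssec:Shaf}

Let $X$ be a smooth projective variety and $\rho$ a homomorphism defined on $\pi_1(X)$. The \emph{monodromy} of an irreducible subvariety is the image under $\rho$ of the fundamental group of its normalization. Campana and Koll\'ar \cite{Cam,Kol} constructed a rational fibration $X\dashrightarrow \mathrm{Sh}_\rho(X)$, unique up to birational equivalence, that contracts a subvariety through a very general point if and only if its monodromy is finite. Put $\sd(\rho)=\dim \mathrm{Sh}_\rho(X)$. This number is unchanged by pullback under generically finite surjective maps, and $\sd(\rho\times\rho')\le\sd(\rho)+\sd(\rho')$.

A subvariety through a very general point belongs to a family that covers $X$. Hence its monodromy is normalized by a finite index subgroup of the image of $\rho$; see \cite[Ch.\ 2]{Kol}. We also need the following theorem, which originates in work of Zuo.

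\begin{thm}[{\cite[Th\'eor\`eme 1]{CCE}}]\label{thm:CCE}
If the image of $\rho$ is torsion-free and Zariski dense in a semisimple complex algebraic group, then $\mathrm{Sh}_\rho(X)$ is of general type.
\end{thm}

Until \S\ref{sec:Hecke}, $H$ denotes a simple complex algebraic group of adjoint type, with its split $\Q$-structure and Lie algebra $\h$. Two homomorphisms to such groups are \emph{equivalent} if they differ by an isomorphism of the targets. If $\rho$ is Zariski dense, then $\Ad\rho$ is irreducible and determines the equivalence class of $\rho$. By Goursat's lemma, a product of pairwise inequivalent Zariski dense homomorphisms is Zariski dense in the product of the targets. For a finitely generated group, Zariski density is a Zariski open condition on $\rho$ \cite[Prop.\ 8.2]{AB}.

An \emph{$m$-small representation} of $\Gam$ is a Zariski dense homomorphism $\rho:\Gam_1\to H$ with $[\Gam:\Gam_1]\le m$ and $\dim H\le m$. The subgroup $\Gam_1$ need not be a congruence subgroup. We always assume $n>m$.

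\begin{lem}\label{lem:cusp}
Let $\rho$ be $m$-small, and let $\Gam_2\subset\Gam_1$ be a finite index subgroup with $\rho(\Gam_2)$ torsion-free. Then $\rho|_{\Gam_2}$ factors through $\pi_1(X_2)$.
\end{lem}

\begin{proof}
Let $\Lam$ be a cusp group of $\Gam_2$. A finite index subgroup $\Lam'$ has image with connected nilpotent Zariski closure, which is the product of a torus and a unipotent group $U$. The projection $\Lam'\to U$ extends to the complexified Heisenberg group. Since $\dim U<2n-1$, the extension has a kernel of positive dimension, and such a kernel contains the center. Thus $\rho(\Lam')$ is abelian. The center of $\Lam$ therefore has finite, hence trivial, image.
\end{proof}

Such a $\Gam_2$ exists by Selberg's lemma. We define $\sd(\rho)$ using $X_2$, and the result is independent of $\Gam_2$.

\subsection{Higgs bundles and variations of Hodge structure}\label{ssec:Higgs}

We use Simpson's correspondence between semisimple local systems on a smooth projective variety and polystable Higgs bundles $(\cE,\theta)$ with vanishing Chern classes \cite{Sim92}. It is compatible with pullback. We need three further facts.
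\begin{enumerate}
\item[(a)] The local systems of a given rank with nilpotent Higgs field form a compact subset of the character variety \cite[Thms.\ 6.11 and 7.18]{Sim94}.
\item[(b)] A reductive representation that is rigid as a homomorphism into its Zariski closure underlies a polarized complex variation of Hodge structure \cite[Lem.\ 4.5]{Sim92}.
\item[(c)] If $Y\to X$ is surjective on $\pi_1$, and the pullback of a local system underlies such a variation, then so does the local system itself \cite[Cor.\ 4.3]{Sim92}.
\end{enumerate}

Suppose that $\rho:\pi_1(X)\to H$ is Zariski dense and that $\Ad\rho$ underlies a variation. Then $\rho$ takes values in a real form of $H$, and there is an equivariant holomorphic period map $f:\widetilde X\to H/Q$, where $Q$ is parabolic. Its image lies in an open orbit of the real form with compact stabilizers. The $(1,1)$-form $\eta=i\tr(\theta\wedge\theta^*)$ is closed and semipositive, with kernel $\ker df$. It vanishes identically if and only if $\rho$ is unitary. Since the harmonic metric on an irreducible local system is unique up to scale, $\eta$ depends only on the equivalence class of $\rho$.

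\section{Proof of Theorem \ref{thm:Main3}}\label{sec:Gap}

We normalize the volume of $M$ to be one. Norms of forms are chosen so that $|dz_1\wedge\dots\wedge dz_k|=1$ at the origin of $\B^n$. The point of the first lemma is that its constant does not depend on $n$.

\begin{lem}\label{lem:Ray}
Let $1\le k<n$ and let $s$ be a holomorphic section of $(\Omega^k_M)^{\otimes\ell}$. Suppose that, near every point where it is nonzero, $s$ is the $\ell$-th power of a closed decomposable holomorphic $k$-form $\sigma$. If $w=|s|^{1/\ell}$ is square integrable, then $w\in W^{1,2}(M)$ and
\[
\int_M|\nabla w|^2\le k(k+1)\int_M w^2 .
\]
\end{lem}

\begin{proof}
We work on the open set $\{w>0\}$ and put $\phi=w^2$ and $u=\log\phi$. The kernel of $\sigma$ is the \emph{vertical} subspace of the tangent space, and its orthogonal complement is the \emph{horizontal} subspace. Move a given point to the origin so that $\sigma(0)$ is a multiple of $dz_1\wedge\dots\wedge dz_k$. At that point put
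\[
\square_hu=\sum_{j\le k}\partial_j\bar\partial_ju,\qquad \square_vu=\sum_{j>k}\partial_j\bar\partial_ju,
\]
and split $\partial u=\partial_hu+\partial_vu$ in the same way. Note that $|\nabla w|^2=\phi|\partial u|^2$.

On the totally geodesic ball $\B^k=\{z_{k+1}=\dots=z_n=0\}$, the form $\sigma$ restricts to $g\,dz_1\wedge\dots\wedge dz_k$ with $g$ holomorphic. Restriction decreases length, so $\phi\ge|g|^2(1-|z|^2)^{k+1}$ on $\B^k$, with equality at the origin. Hence
\begin{equation}\label{eq:hor}
\square_hu\ge-k(k+1).
\end{equation}

The form $\Psi=c\,\sigma\wedge\bar\sigma\wedge\kappa^{n-k-1}$ is closed and globally defined on $\{w>0\}$. For a suitable constant $c$ we have $\frac i2\partial\bar\partial u\wedge\Psi=\phi\,\square_vu\;d\mathrm{vol}$. Let $\zeta\ge0$ be smooth with compact support in $\{w>0\}$. Stokes' theorem for $\Psi$, and Green's formula, give respectively
\begin{align*}
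\int\zeta\phi\,\square_vu&=-\operatorname{Re}\int\phi\,\langle\partial_v\zeta,\partial_vu\rangle,\\
\int\zeta\phi\,(\square_hu+\square_vu)&=-\int\zeta\phi\,|\partial u|^2-\operatorname{Re}\int\phi\,\langle\partial\zeta,\partial u\rangle .
\end{align*}
Subtracting and using \eqref{eq:hor}, we obtain
\[
\int\zeta\phi\,|\partial u|^2+\operatorname{Re}\int\phi\,\langle\partial_h\zeta,\partial_hu\rangle\le k(k+1)\int\zeta\phi .
\]

Take $\zeta=\chi^2b(u)$. Here $\chi:M\to[0,1]$ has compact support, and $b:\R\to[0,1]$ is nondecreasing and vanishes near $-\infty$. The term containing $b'$ is nonnegative and can be dropped. The Cauchy--Schwarz inequality then gives, for $0<\delta<1$,
\[
(1-\delta)\int\chi^2b(u)\,\phi\,|\partial u|^2\le k(k+1)\int\phi+\delta^{-1}\int\phi\,|\partial\chi|^2 .
\]
Since $M$ is complete, we can let $\chi\to1$ with $\sup|\partial\chi|\to0$. Then let $b\to1$ and $\delta\to0$. This proves the inequality on $\{w>0\}$. Finally, $w$ is the limit in $W^{1,2}$ of the locally Lipschitz functions $\max(w-\epsilon,0)$.
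\end{proof}

\begin{lem}\label{lem:pencil}
Let $s_0,s_1$ be linearly independent sections of $(\Omega^k_M)^{\otimes\ell}$ that are linearly dependent at every point. If all their linear combinations satisfy the hypotheses of Lemma \ref{lem:Ray}, then $\lambda_1(M)\le 2^{6\ell+6}k(k+1)$.
\end{lem}

\begin{proof}
For $c\in\C^2$ put $w_c=|c_0s_0+c_1s_1|^{1/\ell}$, let $\overline w_c$ be its mean, and put $\nu(c)=\overline w_c^{\,\ell}$. The function $\nu$ is continuous and positive away from $0$, and $\nu(tc)=|t|\nu(c)$. Choose a basis $e_0,e_1$ of $\C^2$ in the compact set $\{\nu=1\}$ that maximizes $|\det(e_0,e_1)|$, and use it as the coordinate basis. Maximality gives $\nu(c)\ge\max(|c_0|,|c_1|)$. In particular $\nu\ge2^{-1/2}$ on the unit sphere.

The set $A$ where $w_{e_0}\le4$ and $w_{e_1}\le4$ has measure at least $\frac12$. For $x\in A$ we have $w_c(x)^\ell=|c_0t_0+c_1t_1|$ for some $t\in\C^2$ with $|t|^2\le2\cdot16^\ell$. When $c$ is uniformly distributed on the unit sphere and $t\neq0$, the ratio $|c_0t_0+c_1t_1|^2/|t|^2$ is uniformly distributed on $[0,1]$. Thus $w_c(x)\le\frac12\overline w_c$ with probability at least $2^{-6\ell-2}$.

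By Fubini's theorem there is a $c$ for which $w_c\le\frac12\overline w_c$ on a set of measure at least $2^{-6\ell-3}$. For this $c$ we have $\Var(w_c)\ge2^{-6\ell-5}\,\overline w_c^{\,2}$, and so $\int w_c^2\le2^{6\ell+6}\Var(w_c)$. On the other hand, Lemma \ref{lem:Ray} gives $\lambda_1(M)\Var(w_c)\le k(k+1)\int w_c^2$.
\end{proof}

We use the following consequence of a theorem of Hacon, McKernan and Xu \cite[Thm.\ 1.4]{HMX}. For each $k\ge1$ there is an integer $\ell(k)$ such that
\[
\dim H^0(Y,\ell(k)K_Y)^\Phi\ge2
\]
whenever $Y$ is a smooth projective $k$-fold of general type and $\Phi$ is a finite group acting on $Y$. In fact, they show that these invariant sections map $Y/\Phi$ birationally onto its image. Theorem \ref{thm:Main3} follows from the next statement, applied with $M_2$ a Galois cover by a neat congruence subgroup of $G(F)$.

\begin{prop}\label{prop:equiv}
Let $M$ be the quotient by a neat congruence lattice, and let $M_2\to M$ be a finite Galois cover with group $\Phi$. Suppose that there is a dominant rational map $p:M_2\dashrightarrow Y$ to a variety of general type of dimension $k$, with $1\le k<n$, that is equivariant for a birational action of $\Phi$ on $Y$. Then $n\le2^{6\ell(k)+6}k(k+1)+1$.
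\end{prop}

\begin{proof}
After a birational modification, $Y$ is smooth and projective and $\Phi$ acts regularly. Put $\ell=\ell(k)$ and choose a pencil of $\Phi$-invariant sections of $\ell K_Y$. Their pullbacks are holomorphic sections of $(\Omega^k)^{\otimes\ell}$ on $X_2$, since $p$ is defined outside codimension two. They are invariant, so they descend to $M$.

At a general point, each of them is the $\ell$-th power of the pullback of a local holomorphic volume form of $Y$. This root is closed and decomposable, and by continuity the same holds wherever the section is nonzero. In a cusp, \eqref{eq:cusp} gives $|s|^{2/\ell}=O(t^k)$, while the volume form is comparable to $t^{-n-1}dt$. As $k<n$, the function $|s|^{1/\ell}$ is square integrable. Now apply Lemma \ref{lem:pencil} and \eqref{eq:gap}, which also holds for $M$ because $\lambda_1$ can only decrease in finite covers.
\end{proof}

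The cover $M_2$ need not be a congruence cover. This is what allows the application to representations.

\begin{prop}\label{prop:large}
Given $m$ and $k$, there is an $n_0$ such that, for $n\ge n_0$, every $m$-small representation $\rho$ of $\Gam$ satisfies $\sd(\rho)>k$.
\end{prop}

\begin{proof}
Write $\Gam=\bigcup_{i=1}^b\Gam_1\gamma_i$ with $b\le m$. Let $\Gam_2\subset\Gam_1$ be normal of finite index in $\Gam$, and define
\[
\rho^*:\Gam_2\to H^b,\qquad \rho^*(\gamma)=\bigl(\rho(\gamma_i\gamma\gamma_i^{-1})\bigr)_i .
\]
Shrinking $\Gam_2$, we may assume that $\rho(\Gam_2)$ is torsion-free and that the Zariski closure of $\rho^*(\Gam_2)$ is connected. This closure maps onto every factor, so it is semisimple. By Lemma \ref{lem:cusp} and Theorem \ref{thm:CCE}, $\mathrm{Sh}_{\rho^*}(X_2)$ is of general type. Its dimension is positive, because the image of $\rho^*$ is infinite, and it is at most $m\sd(\rho)$.

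The kernel of $\rho^*$ is normal in $\Gam$. By uniqueness, the Shafarevich map is therefore equivariant for a birational action of $\Gam/\Gam_2$. If $\sd(\rho)\le k$, then Proposition \ref{prop:equiv} bounds $n$ in terms of $mk$.
\end{proof}

\section{Proof of Theorem \ref{thm:Main2}}\label{sec:Rigid}

We begin with two general statements about projective varieties. The first is a form of Zuo's factorization theorem \cite{Zuo}. The bound on the dimension is essential for us, so we give a complete proof.

\begin{prop}\label{prop:fact}
Let $X$ be a smooth projective variety and let $\rho:\pi_1(X)\to H$ be Zariski dense. If the Higgs field of $\Ad\rho$ is not nilpotent, then $\sd(\rho)\le\dim H$.
\end{prop}

\begin{proof}
Let $(\cE,\theta)$ be the Higgs bundle. We are free to replace $X$ by a smooth generically finite cover. So we may assume that the distinct eigenvalues of $\theta$ are holomorphic $1$-forms $\omega_1,\dots,\omega_p$, and that the generalized eigensheaves extend to subbundles $\cE_1,\dots,\cE_p$ of $\cE$. Since $\theta$ is traceless and not nilpotent, $2\le p\le\dim H$.

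Let $W$ be the span of the $\omega_i$, and consider the foliation defined by $W$. Its rational first integrals form an algebraically closed subfield of $\C(X)$ of transcendence degree at most $p$. After blowing up, this subfield is the function field of the base of a fibration $X\to Y$. Let $Z$ be a general fiber.

Let $\Del$ be the divisor of the determinant of $\bigoplus\cE_i\to\cE$. It is effective. It is also nef: the pullback of $(\cE,\theta)$ to any curve is polystable of degree zero, so each $\cE_i$ has nonpositive degree on that curve. We claim that $\Del\cap Z=\emptyset$. Granting this, the Higgs bundle splits over $Z$, so the monodromy of $Z$ is not Zariski dense in $H$. It is normal in the image of $\rho$, so it is trivial. Thus $\sd(\rho)\le\dim Y\le\dim H$.

Suppose that the claim is false. Then $e=\dim Z$ is positive, and so the leaves have positive dimension. Let $R=\{\omega_i-\omega_j:i\ne j\}$. For $\al\in R$, let $a_\al:X\to A_\al$ be the Albanese map followed by the quotient by the largest abelian subvariety on which $\al$ vanishes. Then $\al$ is pulled back from $A_\al$, and $a_\al$ contracts every irreducible subvariety on which $\al$ restricts to zero. We make three observations.

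(i) \emph{The space $W_Z$ of restrictions of forms in $W$ injects into $T^*_zZ$ at a general point $z$.} Let $K_z\subset W$ be the kernel of the restriction to the tangent space of the fiber through $z$. If $g$ is a local primitive of $(\omega_1,\dots,\omega_p)$, then $K_z$ is the annihilator of the tangent space of $g(Z)$ at $g(z)$. So the rational map $z\mapsto K_z$ is constant along the leaves, and hence on $Z$. Therefore the forms in $K_z$ vanish identically on $Z$. Put $r=\dim W_Z$. Then $r$ is the codimension of the leaves in $Z$, and $r<e$.

(ii) \emph{On each component of $\Del|_Z$, some $\al\in R$ with $\al|_Z\ne0$ restricts to zero.} The map $\bigoplus\cE_i\to\cE$ is an isomorphism wherever the covectors $\omega_i$ are distinct. So each component of $\Del$ lies in the zero locus of some $\al\in R$. A component that meets $Z$ dominates $Y$. If $\al|_Z$ were zero, then $\al$ would be pulled back from an open subset of $Y$, and it could not vanish along such a component.

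(iii) \emph{If $\al|_Z\neq0$, then $a_\al$ is not constant along the leaves in $Z$.} Otherwise, as $Z$ is general, $a_\al$ would be a first integral. It would then be constant on $Z$.

From now on we work on $Z$, and write $\Del$ for $\Del|_Z$. Let $L$ be an ample class. Let $\eta=i\sum\beta_k\wedge\bar\beta_k$, where the $\beta_k$ form a basis of $W_Z$. Let $j$ be the largest integer with $\Del\cdot\eta^j\cdot L^{e-1-j}>0$. By (ii), $j\le r-1$. On $H^{1,1}(Z,\R)$ consider the form
\[
q(x,y)=x\cdot y\cdot\eta^j\cdot L^{e-2-j}.
\]
By the mixed Hodge index theorem \cite{DN}, applied to $\eta+\epsilon L$, the form $q$ has at most one positive square. Consequently:
\begin{equation}\label{eq:HI}
q(y,y)>0,\quad q(x,y)=0,\quad q(x,x)\ge0\quad\Longrightarrow\quad q(x,L)=0 .
\end{equation}
We have $q(\Del,\eta)=0$, $q(\Del,\Del)\ge0$ and $q(\Del,L)>0$. So \eqref{eq:HI} forces $q(\eta,\eta)=0$. By (i), $\eta$ has generic rank $r$, and it follows that $j=r-1$.

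Choose a component $D$ of $\Del$ with $q(D,L)>0$, and choose $\al$ for $D$ as in (ii). Let $\Del_\al$ be the part of $\Del$ supported on the components on which $\al$ restricts to zero. Then $q(\Del_\al,L)>0$. On the intersection of a component of $\Del_\al$ with a component of $\Del-\Del_\al$, two independent forms of $W_Z$ restrict to zero, so $\eta^{r-1}$ does too. Hence
\[
q(\Del_\al,\Del_\al)=q(\Del_\al,\Del)\ge0 .
\]
Let $y$ be the pullback of a flat K\"ahler form on $A_\al$. Then $q(\Del_\al,y)=0$, since $a_\al$ contracts the components of $\Del_\al$. We may scale $y$ so that $y\ge i\al\wedge\bar\al$. As $i\al\wedge\bar\al\wedge\eta^{r-1}$ is a positive constant multiple of $\eta^r$, we get
\[
q(y,y)\ge c\;y\cdot\eta^r\cdot L^{e-r-1}
\]
with $c>0$. The right side is positive by (iii). This contradicts \eqref{eq:HI} and proves the claim.
\end{proof}

The second statement is proved by the counting argument of Esnault--Groechenig \cite{EG} and Klevdal--Patrikis \cite{KP}, with finiteness in place of cohomological rigidity. We use the following consequence of Drinfeld's theorem on pro-semisimple completions \cite[Thm.\ 1.4.1]{Dri}. Let $X_0$ be a smooth connected variety over a finite field of characteristic $p$, and let $S$ be a split semisimple group over $\Q$. If $\pi_1^{\mathrm{et}}(X_0)$ has a continuous Zariski dense homomorphism to $S(\Qb_\ell)$ for one prime $\ell\ne p$, then it has one for every prime $\ell\ne p$.

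\begin{lem}\label{lem:int}
Let $X$ be a smooth projective variety. Suppose that there are only finitely many equivalence classes of Zariski dense homomorphisms $\rho:\pi_1(X)\to H$. Then, for each of them, all eigenvalues of $\Ad\rho$ are algebraic integers.
\end{lem}

\begin{proof}
Let $t$ be the number of classes. They are permuted by $\Aut(\C)$, so they have representatives over a number field. The product $\rho^*:\pi_1(X)\to H^t$ of these representatives is Zariski dense. Since $\pi_1(X)$ is finitely generated, there is a prime $\ell$ for which the image has compact closure $C$ in $H^t(\Qb_\ell)$. The group $C$ is virtually pro-$\ell$.

Spread $X$ out over a finitely generated ring. For every large prime $p$, this gives a smooth projective specialization $X_0$ over a finite field of characteristic $p$, and $p$ is prime to the order of $C$. Let $\overline X_0$ be its geometric fiber. The specialization map $\pi_1^{\mathrm{et}}(X)\to\pi_1^{\mathrm{et}}(\overline X_0)$ is surjective, and it is an isomorphism on maximal prime-to-$p$ quotients \cite[Exp.\ X]{SGA}. So $\rho^*$ factors through $\pi_1^{\mathrm{et}}(\overline X_0)$.

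Frobenius permutes the $t$ classes. A power of it therefore acts on $\rho^*$ as conjugation by some $g\in H^t(\Qb_\ell)$. The element $g$ normalizes $C$. In each factor it thus normalizes the order spanned by $\Ad C$ in $\operatorname{End}(\h)$, so $g$ lies in a compact subgroup. Hence, after a finite extension of the ground field, $\rho^*$ extends continuously to $\pi_1^{\mathrm{et}}(X_0)$.

By Drinfeld's theorem, for each prime $\ell'\ne p$ there is a continuous Zariski dense homomorphism $\pi_1^{\mathrm{et}}(X_0)\to H^t(\Qb_{\ell'})$. It remains Zariski dense on $\pi_1^{\mathrm{et}}(\overline X_0)$, which is normal with abelian quotient. Its components give $t$ pairwise inequivalent Zariski dense representations of $\pi_1(X)$ with bounded image. Under any isomorphism $\Qb_{\ell'}\cong\C$, these exhaust the $t$ classes. So the eigenvalues are integral at all places not above $p$. Using two values of $p$ finishes the proof.
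\end{proof}

We now return to $\Gam$. By the \emph{conjugates} of $\rho$ we mean its images under $\Aut(\C)$.

\begin{prop}\label{prop:rigid}
Given $m$, there is an $n_0$ such that the following hold for $n\ge n_0$ and for all $\Gam_1$ and $H$ with $[\Gam:\Gam_1]\le m$ and $\dim H\le m$.
\begin{enumerate}
\item There are finitely many equivalence classes of Zariski dense homomorphisms $\rho:\Gam_1\to H$, and the eigenvalues of each $\Ad\rho$ are algebraic integers.
\item Each $\Ad\rho$ underlies a variation of Hodge structure on $X_2$, for any $\Gam_2$ as in Lemma \ref{lem:cusp}. In the compact case it does so on $M_1$.
\item Each $\rho$ has a nonunitary conjugate, and has more than $m$ pairwise inequivalent conjugates.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $n_0$ as in Proposition \ref{prop:large}, with $k=m^2$. Recall that $\Gam_1=\pi_1(Y_1)$.

Suppose that there are infinitely many classes. Then some function $\rho\mapsto\tr\Ad\rho(\gamma)$ takes infinitely many values on the variety of Zariski dense homomorphisms, and so it is unbounded. By \S\ref{ssec:Higgs}(a), some Zariski dense $\rho$ has nonnilpotent Higgs field on $Y_1$. Take $\Gam_2$ as in Lemma \ref{lem:cusp}. The Higgs field on $X_2$ restricts to the one on the preimage of $Y_1$, so it is not nilpotent either. Proposition \ref{prop:fact} gives $\sd(\rho)\le m$, a contradiction. Lemma \ref{lem:int}, applied to $Y_1$, completes the proof of (1).

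By (1) and the openness of Zariski density, each $\rho$ is rigid. So (2) follows from \S\ref{ssec:Higgs}(b), applied to $Y_1$, and from \S\ref{ssec:Higgs}(c).

For (3), let $\rho_1,\dots,\rho_t$ represent the classes of conjugates of $\rho$, and let $\rho^*$ be their product. The traces of $\bigoplus\Ad\rho_i$ are rational integers. Its image spans the algebra $A=\bigoplus_i\operatorname{End}(\h)$, so it contains a basis $(g_j)$ of $A$. The injective linear map $g\mapsto(\tr gg_j)_j$ sends the image to integer points. Thus $\rho^*$ has discrete image. This image is infinite, so the $\rho_i$ are not all unitary.

Choose $\Gam_2$ with $\rho^*(\Gam_2)$ torsion-free. The product of the period maps then descends to a holomorphic map from $X_2$ to a complex manifold of dimension at most $tm$. The components of its fibers have trivial monodromy. Hence $m^2<\sd(\rho)\le tm$, and so $t>m$.
\end{proof}

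It remains to pass from simple groups to $\GL_m$.

\begin{lem}\label{lem:reduce}
Given $m$, there are integers $m'$ and $n_0$ such that the following hold for $n\ge n_0$.
\begin{enumerate}
\item Every subgroup of index at most $m$ in $\Gam$ has finitely generated commutator subgroup.
\item If $\tau:\Gam\to\GL_m(\C)$ does not have virtually nilpotent image, then $\Gam$ has an $m'$-small representation. If $\tau$ takes values in $\GL_m(\Q)$, then this representation can be chosen to have at most $m$ inequivalent conjugates.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Gam_1$ have index at most some fixed bound $b$. For $n$ large, $Y_1$ has no fibration onto a hyperbolic orbifold curve of positive genus. Indeed, such an orbifold has a Teichm\"uller space of positive dimension. This would give infinitely many inequivalent Zariski dense homomorphisms $\Gam_1\to\mathrm{PGL}_2(\C)$, contrary to Proposition \ref{prop:rigid}. Delzant \cite[Thm.\ 1.1 and Lem.\ 3.1]{Del} proved that, in the absence of such fibrations, the commutator subgroup $\Gam_1'$ is finitely generated and $\Gam_1/\Gam_1''$ is virtually nilpotent. This proves (1).

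Suppose that $\tau(\Gam)$ is virtually solvable. By theorems of Jordan and Mal'cev, there is a subgroup $\Gam_1$, of index bounded in terms of $m$, whose image $T$ is triangularizable \cite[Thm.\ 3.6 and Cor.\ 10.11]{Weh}. Then $T'$ is nilpotent, and $T/T''$ is virtually nilpotent by the previous paragraph. Let $T_0$ be the preimage in $T$ of the Fitting subgroup of $T/T''$. It has finite index and contains $T'$. Since $T'$ and $T_0/T''$ are both nilpotent, $T_0$ is nilpotent by P.\ Hall's criterion.

So in (2) we may assume that $\tau(\Gam)$ is not virtually solvable. Take the identity component of its Zariski closure, and divide by the radical and then by the center. The result is a product $H_1\times\dots\times H_t$ of simple adjoint groups, with $1\le t\le m$ and $\dim H_i\le m^2$. The group $\Gam$ acts on this product, and the subgroup $\Gam_1$ acting by inner automorphisms has index at most $t!\,6^t$. We obtain Zariski dense homomorphisms $\rho_i:\Gam_1\to H_i$. If $\tau$ is rational, then $\bigoplus\Ad\rho_i$ is defined over $\Q$, so $\Aut(\C)$ permutes the classes of the $\rho_i$. Take $m'=\max(m!\,6^m,m^2)$.
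\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Main2}]
For neat congruence subgroups of $G(F)$, part (1) follows from Lemma \ref{lem:reduce}(2) and Proposition \ref{prop:rigid}(3). Part (2) is Proposition \ref{prop:rigid}(1), and part (3) is Lemma \ref{lem:reduce}(1).

An arbitrary congruence lattice contains such a subgroup $\Gam_0$ with finite index, and (1) passes from $\Gam_0$ to the larger group. So does (2), since a Zariski dense homomorphism to a centerless connected group is determined by its restriction to a finite index subgroup. For (3), let $\Gam_1$ have index at most $m$ and put $\Gam_2=\Gam_1\cap\Gam_0$. Then $\Gam_1'\cap\Gam_2$ has finite index in $\Gam_1'$, and it is an extension of a finitely generated abelian group by the finitely generated group $\Gam_2'$.
\end{proof}

\section{Proof of Theorem \ref{thm:Main1}}\label{sec:Hecke}

In this section $F\ne\Q$, $[F:\Q]\le d$, and $n\ge7$. By Proposition \ref{prop:rigid}, what remains is to exclude variations of Hodge structure with many Galois conjugates.

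Let $\cH$ be the direct limit of the spaces $H^{1,1}(\B^n/\Gam,\C)$ over all neat congruence subgroups $\Gam\subset G(F)$. The group $G(F)$ acts on $\cH$. By strong approximation, this action extends to an action of $G(\mathbb A_{F,f})$ with open stabilizers. We use the case $a=b=q=1$ of the automorphic surjectivity theorem of Bergeron, Millson and Moeglin.

\begin{thm}[\cite{BMM}]\label{thm:BMM}
The primitive part of $\cH$ is spanned by classes of theta lifts from unitary groups of two-dimensional skew-Hermitian spaces over $E$.
\end{thm}

A theta lift depends linearly and equivariantly on its Schwartz function. So, for each finite place $v$, the primitive part of $\cH$ is a quotient, as a $G(F_v)$-module, of a direct sum of Weil representations of dual pairs $\mathrm U(V_v)\times\mathrm U(W_v)$ with $\dim W_v=2$. These have rank at most two in the sense of Howe \cite{How}. The next lemma turns this into a linear relation whose length is independent of both $n$ and the level.

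\begin{lem}\label{lem:Hecke}
Let $\xi\in\cH$ be a real class that is not a multiple of $[\kappa]$. Then there are elements $g_1=1,g_2,\dots,g_k$ of $G(F)$, with $k\le5^{9d}$, and real numbers $c_1=1,c_2,\dots,c_k$, such that the classes $g_i\xi$ are pairwise distinct and $\sum c_i\,g_i\xi=0$.
\end{lem}

\begin{proof}
Fix a place $v$ above $5$ and put $E_v=E\otimes_FF_v$. Since $n\ge7$, there is a totally isotropic free $E_v$-submodule $I\subset V_v$ of rank three. Let $U\subset G(F_v)$ be the group of elements $u$ with $(u-1)V_v\subset I$ and $(u-1)I^\perp=0$. It is isomorphic to the additive group of Hermitian $3\times3$ matrices over $E_v$. Fix a nontrivial character $\psi$ of $F_v$, and write the characters of $U$ as $\psi_\beta(u)=\psi(\tr u\beta)$ with $\beta$ Hermitian.

In the mixed model of the Weil representation \cite[Ch.\ 2]{MVW}, vectors are functions of $x\in W_v^3$, and $u\in U$ acts as multiplication by $\psi_{\beta(x)}(u)$. Here $\beta(x)$ is a fixed multiple of the Gram matrix of $x$. As $\dim W_v=2$, we have $\det\beta(x)=0$. On $[\kappa]$, the group $U$ acts by $\psi_0$.

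Let $\Lam$ be the stabilizer of $\xi$ in $U$. It is open, and we claim that it is compact. If not, the stabilizer of $\xi$ in $G(F_v)$ is open and unbounded, so it equals $G(F_v)$ by a theorem of Tits \cite{Pra}. By strong approximation, the stabilizer of $\xi$ in $G(F)$ is then dense in $\SU(n,1)$. The harmonic representative of $\xi$ is thus invariant, and so is a multiple of $\kappa$. This was excluded.

The annihilator $\Lam^\perp$ is therefore a $\Z_5$-lattice of rank $9[F_v:\Q_5]\le9d$. The function $P(\beta)=\operatorname{Tr}_{F_v/\Q_5}\det\beta$ is a nonzero cubic form over $\Q_5$. Rescale it so that its coefficients in a basis of $\Lam^\perp$ are integral and not all divisible by $5$. A nonzero cubic polynomial over $\mathbb F_5$ does not vanish at every point. So there is a $\beta_0\in\Lam^\perp$ such that $P$, and hence $\det$, has no zero on $\beta_0+5\Lam^\perp$.

The annihilator of $5^{-1}\Lam$ is $5\Lam^\perp$. Hence the operator $\int_{5^{-1}\Lam}\overline{\psi_{\beta_0}(u)}\,u\,du$ vanishes on each of the Weil representations above, and also on $[\kappa]$. By Theorem \ref{thm:BMM} it vanishes on $\cH$. Thus
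\[
\sum_{u\in5^{-1}\Lam/\Lam}\overline{\psi_{\beta_0}(u)}\;u\xi=0 .
\]
There are at most $5^{9d}$ terms, and the classes $u\xi$ are distinct by the definition of $\Lam$. Each of them equals $g\xi$ for some $g\in G(F)$, since $G(F)$ is dense in $G(\mathbb A_{F,f})$. Now take real parts.
\end{proof}

The next lemma is an Ax--Schanuel statement. Its proof follows the differential method of Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{BCFN}.

\begin{lem}\label{lem:AS}
Let $X$ be a smooth projective variety, let $H=H_1\times\dots\times H_t$ be a product of simple adjoint groups, and let $\rho=(\rho_i):\pi_1(X)\to H$ be Zariski dense. Let $Q\subset H$ be parabolic, and let $f:\widetilde X\to H/Q$ be an equivariant holomorphic map of generic rank $r<\dim H/Q$. Then $\sd(\rho_i)\le r$ for some $i$.
\end{lem}

\begin{proof}
Consider the flat bundle $P=(\widetilde X\times H)/\pi_1(X)$. By GAGA, it is algebraic, and so are the $\h$-valued form $\mu=h^{-1}dh$ on $P$ and the subvariety
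\[
P_f=\{(x,h):hQ=f(x)\}.
\]
The latter has dimension $\dim X+\dim Q$. Choose $(x_0,h_0)\in P_f$ with $x_0$ very general. Let $S$ be a small connected neighborhood of $x_0$ in its fiber of $f$. Let $T\subset P_f$ be the Zariski closure of $S\times\{h_0\}$, and let $Z$ be the closure of the image of $T$ in $X$. Then $Z$ has codimension at most $r$.

The form $\mu$ vanishes on $S\times\{h_0\}$, which is Zariski dense in $T$. So the generic rank of $\mu$ on $T$ is at most
\[
\dim T-\dim S\le r+\dim Q<\dim H .
\]
Let $T^\circ$ be the Zariski open set of smooth points of $T$ where this rank is attained. The subspace $\mathfrak a_y=\mu(T_yT)$ of $\h$ depends algebraically on $y\in T^\circ$. Locally on $T^\circ$, the map $h$ has constant rank, and $\mathfrak a_y$ is the left translate of the tangent space of its image at $h(y)$. Hence $\mathfrak a_y$ is constant on an open piece of $S\times\{h_0\}$. By Zariski density it is a constant subspace $\mathfrak a\ne\h$.

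The Maurer--Cartan equation shows that $\mathfrak a$ is a subalgebra. Its algebraic hull has the same derived algebra as $\mathfrak a$, and $\h$ is perfect. So the hull is the Lie algebra of a proper algebraic subgroup $A\subset H$. The coset $hA$ is locally constant on $T^\circ$, so $\rho$ maps $\pi_1(T^\circ)$ into a conjugate of $A$.

Since $T^\circ$ dominates $Z$, the same holds for a finite index subgroup of the monodromy of $Z$. The identity component of the Zariski closure of this monodromy is therefore a proper subgroup of $H$. It is normal by \S\ref{ssec:Shaf}, so it has trivial image in some $H_i$. Then $\rho_i$ has finite monodromy on $Z$, and $\sd(\rho_i)\le r$.
\end{proof}

\begin{prop}\label{prop:VHS}
Let $\rho$ be a nonunitary $m$-small representation of $\Gam$ such that $\Ad\rho$ underlies a variation of Hodge structure. If $n>5^{9d}m^2$, then $\sd(\rho)\le5^{9d}m^2$.
\end{prop}

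\begin{proof}
Consider Zariski dense homomorphisms from arithmetic subgroups of $G(F)$ to simple adjoint groups. Identify two of them if they become equivalent on a common finite index subgroup, and call the resulting classes \emph{germs}. The group $G(F)$ acts on germs by conjugation, and this action preserves $\sd$. Let $x_0$ be the germ of $\rho$. Each translate $x$ of $x_0$ has a nonconstant period map $f_x$ and a closed semipositive form $\eta_x$ on $\B^n$, as in \S\ref{ssec:Higgs}. The form $\eta_x$ has rank at most $m$, and $g\eta_x=\eta_{gx}$.

The $\Gam$-orbit of $x_0$ has at most $m$ elements. Among all congruence subgroups of $\Gam$, choose one for which the orbit $O$ of $x_0$ is smallest. Every sufficiently deep congruence subgroup is then transitive on $O$, and likewise on any given translate $gO$. Consequently, two translates of $O$ are either equal or disjoint.

Put $\eta=\sum_{x\in O}\eta_x$. This form is invariant under a congruence subgroup, so it defines a class $\xi\in\cH$. It is nonzero and semipositive, and its rank is at most $m^2<n$. Hence $\xi\ne0$ and $\xi^n=0$, so $\xi$ is not a multiple of $[\kappa]$. Take $g_i$ and $c_i$ as in Lemma \ref{lem:Hecke}. Since the classes $g_i\xi$ are distinct, the sets $g_iO$ are distinct, and thus pairwise disjoint. The semipositive forms
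\[
\eta_+=\sum_{c_i>0}c_i\,g_i\eta,\qquad\eta_-=\sum_{c_i<0}|c_i|\,g_i\eta
\]
are cohomologous on a compact quotient $X$ of $\B^n$. We may take $X$ so that all the germs involved are defined on $\pi_1(X)$.

Let $r$ be the maximal rank of $\eta_-$. Then $r\le5^{9d}m^2<n$, and
\[
\int_X\eta_+\wedge\eta_-^{\,r}\wedge\kappa^{n-r-1}=\int_X\eta_-^{\,r+1}\wedge\kappa^{n-r-1}=0 .
\]
The first integrand is nonnegative, so it vanishes identically. Therefore $\ker\eta_-\subset\ker\eta_+$ wherever $\eta_-$ has rank $r$.

Let $O_-$ be the union of the sets $g_iO$ with $c_i<0$, and put $f_-=(f_x)_{x\in O_-}$. Then $\ker df_-=\ker\eta_-$, while $\ker\eta_+\subset\ker df_{x_0}$. So $f=(f_{x_0},f_-)$ has the same generic rank $r$ as $f_-$. Since $f_{x_0}$ is nonconstant, the target of $f$ has strictly larger dimension than that of $f_-$. Thus $r$ is less than the dimension of the target of $f$.

The germs in $O_-$ are distinct from $x_0$ and from each other. So the product of the corresponding representations of $\pi_1(X)$, together with $\rho$, is Zariski dense. By Lemma \ref{lem:AS}, one of these germs has $\sd\le r$. It is a translate of $x_0$, so $\sd(\rho)\le r$.
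\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Main1}]
We may assume that $\Gam$ is a neat congruence subgroup of $G(F)$. Let $n$ be large in terms of $m$ and $d$, and suppose that some homomorphism $\Gam\to\GL_m(\C)$ does not have virtually nilpotent image. By Lemma \ref{lem:reduce}, $\Gam$ has an $m'$-small representation, where $m'$ depends only on $m$. By Proposition \ref{prop:rigid}, it has a nonunitary conjugate $\rho$, and $\Ad\rho$ underlies a variation of Hodge structure. Proposition \ref{prop:VHS} gives $\sd(\rho)\le5^{9d}(m')^2$. This contradicts Proposition \ref{prop:large}.
\end{proof}

\begin{rem}
Our bounds on $n$ are not explicit, because the integer $\ell(k)$ of \cite{HMX} is not. The tautological representation shows that $N(m,d)\ge m$ is necessary.
\end{rem}

\begin{rem}
We have not proved Theorem \ref{thm:Main1} for nonuniform lattices, since we use Theorem \ref{thm:BMM} only for compact quotients. In that case, Proposition \ref{prop:rigid} shows that a counterexample would give an integral variation of Hodge structure of small rank with many Galois conjugates. The degree $d$ enters only through the length of the relation in Lemma \ref{lem:Hecke}. We do not know whether this dependence is necessary.
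\end{rem}

\end{document}
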